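\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\advance\textwidth by 1.2in \advance\oddsidemargin by -.6in \advance\evensidemargin by -.6in
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}
\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\bc}{\mathbb C}
\newcommand{\ba}{\mathbb A}
\newcommand{\bp}{\mathbb P}
\newcommand{\bq}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\pr}{\operatorname{pr}}

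\begin{document}

\title[Defining relations of fusion products]{Defining relations of fusion products in classical types, and a counterexample}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjectured presentation of the fusion product of two finite-dimensional irreducible representations for all classical simple Lie algebras and for $G_2$, with no restriction on the highest weights. We deduce the Schur positivity conjecture for two factors and the defining relations of PBW graded modules in these types. We also show that the conjectured presentation is false in types $E_7$ and $E_8$. The types $F_4$ and $E_6$ remain open.
\end{abstract}

\maketitle

\section{Introduction}\label{section1}

Let $\lie g$ be a complex simple Lie algebra. The fusion product $V(\lambda)*V(\mu)$ of B.~Feigin and Loktev \cite{FL} is a cyclic graded module for the current algebra $\lie g[t]$ whose underlying $\lie g$-module is $V(\lambda)\otimes V(\mu)$. Its generator satisfies some evident relations, one family for each positive root, and these define a module $\cF_{\lambda,\mu}$. A conjecture of E.~Feigin (see \cite{Fo} and \cite[Conjecture 2.3]{FlFL}) predicts that the surjection $\cF_{\lambda,\mu}\to V(\lambda)*V(\mu)$ is an isomorphism. The literature contains the following cases:
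\begin{enumerate}
\item $\lie g=\lie{sl}_2$ \cite{FF};
\item $\lie g=\lie{sl}_n$, for multiples of fundamental weights \cite{Fo} or for $\mu\gg\lambda$ \cite{FFL1};
\item $\lambda=\mu$ \cite{KL};
\item types $A_2$ and $C_2$, and type $G_2$ when $\lambda$ or $\mu$ is a multiple of $\varpi_1$ \cite{BK}.
\end{enumerate}
The last result, due to Barth and Kus, is the starting point of this paper.

Part of the interest in the conjecture comes from Schur positivity. It implies that tensor product multiplicities grow when $\lambda$ and $\mu$ are moved closer together with their sum fixed. This monotonicity was conjectured in type $A$ by Lam, Postnikov and Pylyavskyy (see \cite{DP}) and in all types by Chari, Fourier and Sagaki \cite{CFS}. Speyer \cite{Sp} recently proved it in type $A$ by combinatorial methods.

We prove Feigin's conjecture for all $\lambda,\mu$ in types $A_n,B_n,C_n,D_n$ and $G_2$ (Theorem~\ref{mainthm}). In particular, the rank two case is now complete, and Schur positivity holds for orthogonal and symplectic Lie algebras. In general, however, the conjecture is false (Theorem~\ref{counter}): in type $E_7$ it fails for a pair of fundamental weights, and it also fails in type $E_8$. We have not been able to decide it in types $F_4$ and $E_6$.

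The proof is geometric. Let $X$ be the flag variety. We compare $\cF_{\lambda,\mu}^*$ with the space of leading terms, along the diagonal, of sections of a line bundle on $X\times X$. In degree one this is the setting of the Gaussian map studied by Kumar \cite{Ku}, and its relation to PBW filtrations was used by Hague \cite{Ha}. Under a condition on one log canonical threshold, we degenerate $X\times X$ to a normal compactification of the tangent bundle $TX$ on which every section lifts. This step adapts the construction of special test configurations in K-stability (see \cite{BLX}). We then show that every boundary divisor comes from a positive root, using the symplectic form on spaces of rational curves computed in \cite{FKMM}. Finally we check the threshold condition with a product of minors. That condition is a characteristic zero relative of the maximal Frobenius splittings of \cite{LMP}, and in types $A$ and $C$ our minors are modelled on \cite{LMP,LT,Th}.

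Section~\ref{section2} fixes notation. Section~\ref{section3} contains the theorems, their consequences and a reduction of Theorem~\ref{mainthm} to two propositions. The first is proved in Sections~\ref{section4} and~\ref{section5}, the second in Section~\ref{section6}. The counterexamples occupy Section~\ref{section7}, which does not depend on Sections~\ref{section4}--\ref{section6}.

\section{Notations}\label{section2}

\subsection{}
Write $\lie g=\lie n^-\oplus\lie h\oplus\lie n^+$ and $\lie b=\lie h\oplus\lie n^+$. Let $R^+$ be the set of positive roots, $N=|R^+|$, and let $e_\alpha,h_\alpha,f_\alpha$ be an $\lie{sl}_2$-triple for $\alpha\in R^+$. Simple roots $\alpha_i$ and fundamental weights $\varpi_i$ are numbered as in Bourbaki, $P^+$ is the set of dominant weights and $\rho=\sum\varpi_i$. Let $G\supset B=TU$ be the simply connected group and its Borel subgroup. For $\lambda,\mu\in P^+$ put
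$$k_\alpha=\min\{\lambda(h_\alpha),\mu(h_\alpha)\}.$$

The tensor product of the evaluation modules $V(\lambda)$ and $V(\mu)$ at two distinct points is generated over $\lie g[t]$ by $v_\lambda\otimes v_\mu$. It is filtered by the degree in $t$, and $V(\lambda)*V(\mu)$ is the associated graded module. The module $\cF_{\lambda,\mu}$ is generated by a vector $v$ with the relations
$$\lie n^+[t]v=0,\qquad (h\otimes t^r)v=\delta_{r,0}(\lambda+\mu)(h)v,\qquad (\lie n^-\otimes t^2\bc[t])v=0,$$
$$f_\alpha^{(\lambda+\mu)(h_\alpha)+1}v=0,\qquad (f_\alpha\otimes t)^{k_\alpha+1}v=0\qquad(h\in\lie h,\ \alpha\in R^+).$$
It is finite-dimensional, and there is a graded surjection
\begin{equation}\label{surj}
\cF_{\lambda,\mu}\longrightarrow V(\lambda)*V(\mu).
\end{equation}

\subsection{}
Let $X=G/B$, with base point $o$ and tangent space $\lie q=\lie g/\lie b$ at $o$. Thus $\bc[\lie q]=S(\lie n^+)$. Let $L_\lambda$ be the line bundle with $H^0(X,L_\lambda)=V(\lambda)^*$; we use the same symbol for its pull-backs. The curve $C_\alpha=\overline{\exp(\bc f_\alpha)o}\cong\bp^1$ has $L_\lambda\cdot C_\alpha=\lambda(h_\alpha)$.

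The group $\widehat G=G(\bc[t]/t^2)$ acts transitively on $TX$, with $\lie g\otimes t$ acting by translations in the fibres. A section of $L_{\lambda+\mu}$ on $TX$ restricts to a polynomial on $\lie q$. Define
\begin{align*}
M_{\lambda,\mu}&=\{p\in\bc[\lie q]:\ \partial_\xi^{\,k_\alpha+1}p=0\text{ for all }\alpha\in R^+,\ \xi\in B\cdot f_\alpha\},\\
\cS_{\lambda,\mu}&=\{s\in H^0(TX,L_{\lambda+\mu}):\ (gs)|_{\lie q}\in M_{\lambda,\mu}\text{ for all }g\in G\}.
\end{align*}
The space $M_{\lambda,\mu}$ is finite-dimensional, graded, and stable under $B$ and translations. Hence $\cS_{\lambda,\mu}$ is a finite-dimensional graded $\widehat G$-module. As a $G$-module it is induced from $M_{\lambda,\mu}\otimes\bc_{-\lambda-\mu}$.

\subsection{}\label{cone}
Let $W=X\times X$, let $I$ be the ideal sheaf of the diagonal $\Delta$, and let $L_{\lambda,\mu}=L_\lambda\boxtimes L_\mu$. Let $\cW$ be the blow-up of $W\times\ba^1$ along $\Delta\times\{0\}$, and let $z$ be the coordinate on $\ba^1$. The fibre over $0$ is $\cW_0=\widetilde W+\mathbf P$, where $\mathbf P$ is exceptional and $\widetilde W$ is the blow-up of $W$ along $\Delta$. The two components meet in $E=\bp(TX)$. The open set $\cW^\circ=\cW\setminus\widetilde W$ is smooth over $\ba^1$, with fibre $TX$ over $0$, and
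\begin{equation}\label{rees}
H^0(\cW^\circ,L_{\lambda,\mu})=\bigoplus_{j\in\mathbb Z}z^{-j}H^0(W,I^jL_{\lambda,\mu}),
\end{equation}
where $I^j=\mathcal O_W$ for $j\le0$. The summands with $j\le r$ form the space $H^0(\cW,L_{\lambda,\mu}+r\widetilde W)$.

The restriction of $z^{-j}s$ to $TX$ is the term of order $j$ of $s$ along $\Delta$. On $\lie q\cong\lie n^-$ it is the term of degree $j$ of $\xi\mapsto s(\exp(\xi)o,o)$. We denote the space of all these restrictions by
$$\cG_{\lambda,\mu}\subseteq H^0(TX,L_{\lambda+\mu}).$$
It is the associated graded space of $H^0(W,L_{\lambda,\mu})$, so its dimension is $\dim V(\lambda)\dim V(\mu)$.

For $y\in\lie g$ let $y',y''$ be the vector fields given by $y$ on the two factors of $W$. Then $y'+y''$, $zy'$ and $zy''$ are regular on $\cW^\circ$, and they restrict on $TX$ to $y$, $y\otimes t$ and $-y\otimes t$. In particular, $\cG_{\lambda,\mu}$ is $\widehat G$-stable.

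\begin{lem}\label{dual}
We have $\cS_{\lambda,\mu}\cong\cF_{\lambda,\mu}^*$ and $\cG_{\lambda,\mu}\subseteq\cS_{\lambda,\mu}$. Hence \eqref{surj} is an isomorphism if and only if $\cG_{\lambda,\mu}=\cS_{\lambda,\mu}$.
\end{lem}
\begin{proof}
The module $\cF_{\lambda,\mu}$ is a $\widehat G$-module. The matrix coefficients $g\mapsto\langle\phi,gv\rangle$ embed its dual into $H^0(TX,L_{\lambda+\mu})$. On $\lie q$ they are the polynomials $\langle\phi,\exp(\xi\otimes t)v\rangle$, which lie in $M_{\lambda,\mu}$ by the last defining relation. Conversely, $\cS_{\lambda,\mu}^*$ is generated by evaluation at $0\in\lie q$, and this functional satisfies all the defining relations.

A section of $L_{\lambda,\mu}$ vanishing to order greater than $k_\alpha$ along $\Delta$ vanishes on $C_\alpha\times C_\alpha$. So every element of $\cG_{\lambda,\mu}|_{\lie q}$ has degree at most $k_\alpha$ on the line $\bc f_\alpha$. Since this space is stable under $B$ and translations, it lies in $M_{\lambda,\mu}$.
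\end{proof}

\section{The Main Theorem}\label{section3}

\subsection{}
Our positive result is the following.

\begin{thm}\label{mainthm}
Let $\lie g$ be of type $A_n$, $B_n$, $C_n$, $D_n$ or $G_2$, and let $\lambda,\mu\in P^+$.
\begin{enumerate}
\item The map $\cF_{\lambda,\mu}\to V(\lambda)*V(\mu)$ is an isomorphism of graded $\lie g[t]$-modules.
\item The multiplicity of $V(\nu)$ in degree $r$ of $V(\lambda)*V(\mu)$ is the dimension of
$$\{p\in M_{\lambda,\mu}\cap S^r(\lie n^+)_{\lambda+\mu-\nu}:\ (\operatorname{ad}e_{\alpha_i})^{\nu(h_{\alpha_i})+1}p=0\text{ for all }i\}.$$
\end{enumerate}
\end{thm}

Part (2) describes the multiplicities by linear equations; unlike \cite{BK}, we do not obtain a lattice point count. Some hypothesis on $\lie g$ is necessary:

\begin{thm}\label{counter}
In type $E_7$, the module $V(\varpi_2)$ occurs exactly once in $V(\varpi_5)\otimes V(\varpi_3)$ and at least twice in $\cF_{\varpi_5,\varpi_3}$. In type $E_8$, the map \eqref{surj} is not injective for $\lambda=\varpi_5+m\varpi_8$, $\mu=\varpi_3+m\varpi_8$ and all large $m$.
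\end{thm}

\subsection{}
We record two consequences of Theorem~\ref{mainthm}. The first is the two-factor case of \cite[Conjecture 2.3]{CFS}, in graded form. Its ungraded form was known in type $A$ \cite{Sp} and in the rank two cases of \cite{BK}.

\begin{cor}
Let $\lie g$ be as in Theorem~\ref{mainthm}. Suppose that $\lambda_1+\lambda_2=\mu_1+\mu_2$ with $\lambda_i,\mu_i\in P^+$, and that $\min_i\lambda_i(h_\alpha)\le\min_i\mu_i(h_\alpha)$ for all $\alpha\in R^+$. Then there is a graded surjection $V(\mu_1)*V(\mu_2)\to V(\lambda_1)*V(\lambda_2)$. In particular,
$$[V(\lambda_1)\otimes V(\lambda_2):V(\nu)]\le[V(\mu_1)\otimes V(\mu_2):V(\nu)]\qquad\text{for all }\nu\in P^+.$$
\end{cor}
\begin{proof}
The relations of $\cF_{\mu_1,\mu_2}$ hold in $\cF_{\lambda_1,\lambda_2}$.
\end{proof}

The second concerns the graded module $V^a(\lambda)$ associated with the PBW filtration of $V(\lambda)$. It was proved for types $A$ and $C$ in \cite{FFL1,FFL2}.

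\begin{cor}
Let $\lie g$ be as in Theorem~\ref{mainthm}. Then $V^a(\lambda)\cong S(\lie q)/J$, where the ideal $J$ is generated by the spaces $\mathbf U(\lie n^+)f_\alpha^{\lambda(h_\alpha)+1}$, $\alpha\in R^+$.
\end{cor}
\begin{proof}
Clearly $S(\lie q)/J$ surjects onto $V^a(\lambda)$. For sufficiently dominant $\mu$ we have $M_{\lambda,\mu}=J^\perp$, and restriction $\cS_{\lambda,\mu}\to M_{\lambda,\mu}$ is onto by Serre's theorem. Since $\cS_{\lambda,\mu}=\cG_{\lambda,\mu}$, every nonzero homogeneous element of $J^\perp$ is the lowest term at $o$ of a section $s(\,\cdot\,,o)$ of $L_\lambda$. Thus $\dim J^\perp\le\dim V(\lambda)$.
\end{proof}

\subsection{}
We now reduce Theorem~\ref{mainthm} to two statements. Put $\cA_\lambda=\cG_{\lambda,\lambda}|_{\lie q}$. These are graded subspaces of $\bc[\lie q]$ with $1\in\cA_\lambda$ and $\cA_\lambda\cA_{\lambda'}\subseteq\cA_{\lambda+\lambda'}$. Consider the following condition on $\lie g$.
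\begin{quote}
(K) There are integers $m\ge1$ and $d>mN$ such that the forms of degree $d$ in $\cA_{2m\rho}$ generate an ideal sheaf on $\bp(\lie q)$ with log canonical threshold greater than $1/m$.
\end{quote}

\begin{prop}\label{crit}
If $\lie g$ satisfies \textup{(K)}, then $\cG_{\lambda,\mu}=\cS_{\lambda,\mu}$ for all $\lambda,\mu\in P^+$.
\end{prop}

\begin{prop}\label{check}
Condition \textup{(K)} holds in types $A_n,B_n,C_n,D_n$ and $G_2$.
\end{prop}

Together with Lemma~\ref{dual}, these give Theorem~\ref{mainthm}(1). By Frobenius reciprocity,
$$\Hom_G(V(\nu)^*,\cS_{\lambda,\mu})=\Hom_B(V(\nu)^*,M_{\lambda,\mu}\otimes\bc_{-\lambda-\mu}).$$
The $\lie n^+$-module $V(\nu)^*$ is generated by its lowest weight vector, with defining relations $e_{\alpha_i}^{\nu(h_{\alpha_i})+1}$. This gives part (2).

\section{The degeneration}\label{section4}

In this section and the next we assume (K), fix $\lambda,\mu$ and write $L,\cG,\cS$ for $L_{\lambda,\mu},\cG_{\lambda,\mu},\cS_{\lambda,\mu}$.

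\subsection{}
We follow the terminology of \cite{KM} and use the following results. All varieties in (b) and (c) are $\bq$-factorial and projective over $\ba^1$, and positivity is relative to $\ba^1$.
\begin{enumerate}
\item[(a)] If $S$ is a smooth divisor in a smooth variety $V$ and is not contained in the effective $\bq$-divisor $\Theta$, then $(V,S+\Theta)$ is lc near $S$ if and only if $(S,\Theta|_S)$ is lc \cite{Ka}.
\item[(b)] If $(V,\Theta)$ is klt, $\Theta$ is big and $K_V+\Theta$ is $\bq$-effective, then finitely many $(K_V+\Theta)$-flips and divisorial contractions lead to a model on which $K+\Theta$ is semiample \cite{BCHM}. Such steps preserve dlt pairs, and the components of coefficient one of a dlt pair are normal \cite[3.44, 5.52]{KM}.
\item[(c)] If $(V,\Theta)$ is klt and $F$ is a Weil divisor, then $\mathcal O_V(F)$ is Cohen--Macaulay \cite[5.25]{KM}. If $F-K_V-\Theta$ is ample, then $H^1(V,\mathcal O_V(F))=0$ \cite[Theorem 1-2-5]{KMM}.
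\end{enumerate}

\begin{lem}\label{model}
There is a normal variety $\cY$, projective over $\ba^1$, which contains $\cW^\circ$ as an open subset with complement of codimension at least two, and which has the following properties.
\begin{enumerate}
\item The fibre $Y$ over $0$ is irreducible and normal.
\item If $\cL$ is the reflexive extension of $L$ to $\cY$, then $\cG=H^0(Y_{\mathrm{reg}},\cL)$.
\item The actions of $G$ on $\cW^\circ$ and of $\widehat G$ on $TX$ extend to $\cY$ and $Y$.
\end{enumerate}
\end{lem}
\begin{proof}
Take $m,d$ as in (K), and a rational number $c>1/m$ below the threshold. Let $\lie B$ be the base ideal of $|L_{2m\rho,2m\rho}+d\widetilde W|$ on $\cW$. It is $G$-invariant and trivial outside $\widetilde W$. Its restriction to $E=G\times^B\bp(\lie q)$ is induced by the ideal in (K), so $(E,\lie B^c|_E)$ is lc. Applying (a) twice shows that $(\cW,\cW_0+\lie B^c)$ is lc near $E$. Its non-lc locus is a closed $G$-stable subset of $\widetilde W$. Every nonempty such subset meets $E$, because $\Delta$ is the only closed orbit in $W$. So the pair is lc everywhere.

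Let $\Theta_0$ be $1/m$ times the average of many general members of this linear system. Then $(\cW,\cW_0+cm\Theta_0)$ is lc. As $cm>1$, the pair $(\cW,\cW_0+\Theta_0)$ is dlt. Since $K_{\cW}\sim-L_{2\rho,2\rho}+N\mathbf P$ and $\mathbf P\sim-\widetilde W$, we have
$$K_{\cW}+\Theta_0\sim_\bq\epsilon\widetilde W,\qquad \epsilon=d/m-N>0.$$
Let $\Theta$ be the sum of $\Theta_0$ and $\tau$ times a general member of $|L|$, for a small rational $\tau>0$. Then $(\cW,\cW_0+\Theta)$ is dlt, $(\cW,\Theta)$ is klt, $\Theta_0$ is big over $\ba^1$, and $K_{\cW}+\Theta\sim_\bq\tau L+\epsilon\widetilde W$.

Let $\cY$ be the model given by (b). The stable base locus of $\tau L+\epsilon\widetilde W$ lies in $\widetilde W$, so every step is an isomorphism on $\cW^\circ$. A nonzero section of $L^r$ vanishes along $\Delta$ to order at most a constant times $r$. By \eqref{rees}, the whole of $\widetilde W$ therefore lies in the stable base locus when $\tau$ is small. Sections are preserved by the steps and the divisor is semiample on $\cY$, so $\widetilde W$ is contracted. Thus $Y$ is the closure of $TX$, and $\cY\setminus\cW^\circ$ has codimension at least two. Since $\cW_0\sim0$, the steps are also steps for $K_{\cW}+\cW_0+\Theta$. Hence $(\cY,Y+\Theta)$ is dlt and $Y$ is normal. This proves (1).

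On $\cY$ we have $K_{\cY}+\Theta_0\sim_\bq0$, and $\cL$ is nef. As $\Theta_0$ is big, we can write $\Theta_0\sim_\bq A+\Theta_1$ with $A$ ample and $(\cY,\Theta_1)$ klt. Then $H^1(\cY,\cL)=0$ by (c), so $H^0(\cY,\cL)=H^0(\cW^\circ,L)$ maps onto $H^0(Y,\cL/z\cL)$. The sheaf $\cL/z\cL$ is Cohen--Macaulay, so its sections over $Y_{\mathrm{reg}}$ extend uniquely to $Y$. This proves (2). Note that $\cY$ is smooth over $\ba^1$ along $Y_{\mathrm{reg}}$, so $\cL$ is invertible there.

Finally, $\operatorname{Pic}\cW^\circ=\operatorname{Pic}W$, so a relatively very ample bundle on $\cY$ restricts to some $L_{\lambda',\mu'}$ on $\cW^\circ$ and has the same sections. Hence $G$ acts on $\cY$. Moreover $Y$ is the closure of the $\widehat G$-orbit $TX$ in $\bp(\cG_{\lambda',\mu'}^*)$, which proves (3).
\end{proof}

\section{The boundary divisors}\label{section5}

By Lemma~\ref{model}(2), Proposition~\ref{crit} will follow if no element of $\cS$, viewed as a rational section of $\cL$, has a pole along a prime divisor $D\subseteq Y\setminus TX$. We fix $D$, and let $a$ be the largest order of such a pole.

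\subsection{}\label{arcs}
Choose a smooth $\widehat G$-stable open set $Y^\circ\subseteq Y$ such that $D^\circ=Y^\circ\setminus TX$ is a smooth dense open subset of $D$, and such that the equivariant rational maps to $X$ and to $\bp(\cS^*)$ are regular on $Y^\circ$. The last condition says that $\cS$ generates $\cL(aD^\circ)$. The fibre $Z$ of $Y^\circ\to X$ over $o$ is smooth. It is the union of $\lie q$ and a nonempty smooth divisor $Z\cap D$, and both $B$ and the translations of $\lie q$ act on it.

Call $\phi\in\lie q((u))$ \emph{transversal} if it extends to a formal arc in $Z$ meeting $D$ transversally at $u=0$. Such elements exist. The property is preserved by $B[[u]]$ and by adding elements of $\lie q[[u]]$. We therefore consider only polar parts,
$$\phi\in\lie q((u))/\lie q[[u]]=u^{-1}\lie q[u^{-1}].$$
The group $B[[u]]$ acts on each of these through a finite-dimensional quotient. A transversal polar part defines a map $\bp^1\to Z$ which sends $\infty$ to $0\in\lie q$ and has intersection number one with $D$.

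The constant point $(o,o)$ gives a section $\mathbf o$ of $\cW^\circ\to\ba^1$ through $0\in\lie q$. Let $\cH$ be the scheme of maps $\Gamma$ from $\bp^1$ to a fibre of $\cW^\circ\cup Y^\circ\to\ba^1$ with $\Gamma(\infty)\in\mathbf o$. Each such map meets an open orbit of a group acting on that fibre. So the pull-back of the tangent bundle is generically generated by its sections, and $H^1(\Gamma^*T(-1))=0$. Hence $\cH$ is smooth over $\ba^1$ \cite[II.1.7]{Kol}.

Let $\cH_0$ be a connected component of the fibre of $\cH$ over $0$ which contains a transversal polar part. Every $\Gamma\in\cH_0$ has constant projection to $X$ and intersection number one with $D$. Thus $\Gamma(u)=\phi(u-w)$ for a unique $w\in\bc$ and a transversal polar part $\phi$. Moving $w$, and moving $\phi$ by $B[[u]]$, we stay in $\cH_0$. Therefore
\begin{equation}\label{upper}
\dim B[[u]]\phi\le\dim\cH_0-1.
\end{equation}

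\subsection{}
Let $y_i,y^i$ be dual bases of $\lie g$. By \cite[\S2.1, Lemma 2 and Proposition 2]{FKMM}, the space of maps $(\bp^1,\infty)\to(X,o)$ of a given degree has a nondegenerate bivector $\pi$ with
$$\pi(\ev_u^*\eta,\ev_{u'}^*\eta')=\frac1{u-u'}\sum_i\eta(y_i)\,\eta'(y^i).$$
Here $\ev_u$ is evaluation at $u$, and $\eta,\eta'$ are covectors at $\Gamma(u),\Gamma(u')$. On a dense open set there are \'etale coordinates $w_j,p_j$, where the $w_j$ are the points at which the curve leaves the big cell, and
\begin{equation}\label{sympl}
\pi^{-1}=\sum_jc_j\,d\log p_j\wedge dw_j+\sum_{j\ne l}c_{jl}\,d\log(w_j-w_l)\wedge dw_l
\end{equation}
with constant coefficients. Over $z\neq0$, the components of the fibres of $\cH$ are products of two such spaces. Denote the two bivectors by $\pi',\pi''$.

\begin{lem}\label{lower}
For general $\Gamma=\phi(u-w)$ in $\cH_0$ we have $\dim U[[u]]\phi\ge\dim\cH_0-2$.
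\end{lem}
\begin{proof}
\emph{Step 1.} Put $\Pi=z(\pi'-\pi'')$. Then $(u-u')\,\Pi(\ev_u^*\eta,\ev_{u'}^*\eta')$ equals
$$\sum_i\eta(y_i'+y_i'')\,\eta'\bigl(z(y^i)'\bigr)-\eta(zy_i'')\,\eta'\bigl((y^i)'+(y^i)''\bigr).$$
The vector fields here are regular on $\cW^\circ$ by Section~\ref{cone}. The covectors $\ev_u^*\eta$, with $u$ in any infinite set avoiding $w$, span the relative cotangent space at $\Gamma$. Hence $\Pi$ is regular along $\cH_0$, and its restriction $\Pi_0$ satisfies
$$\Pi_0(\ev_u^*\eta,\ev_{u'}^*\eta')=\frac1{u-u'}\sum_i\eta(y_i)\,\eta'(y^i\otimes t)+\eta(y_i\otimes t)\,\eta'(y^i).$$
Fix $u'\neq w$ and $\eta'$, and put $e=\sum\eta'(y^i\otimes t)y_i$ and $e'=\sum\eta'(y^i)y_i$. Since $\lie b\otimes t$ vanishes on $\lie q$, we have $e\in\lie n^+$. The contraction of $\Pi_0$ with $\ev_{u'}^*\eta'$ is the tangent vector
$$u\longmapsto\frac{[e,\phi(u-w)]+e'}{u-u'}\in\lie q.$$
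A tangent vector to $\cH_0$ is regular away from $w$ and vanishes at $\infty$, so it equals its polar part at $w$. Here this is the polar part of $[e/(u-u'),\phi(u-w)]$, which is tangent to the orbit of $U[[u-w]]$. Thus $\dim U[[u]]\phi\ge\operatorname{rank}\Pi_0$.

\emph{Step 2.} We show that $\Pi_0$ has generic corank at most two. Let $K=\bc(\cH_0)$. The completed local ring of $\cH$ at the generic point of $\cH_0$ is $K[[z]]$. Choose this identification so that lifts of a transcendence basis of $K$ are constant in $z$. The relative differential $d$ then acts coefficientwise, also on the Puiseux series over $\overline K$.

The coordinates $w_j,p_j$ of both factors are algebraic functions on $\cH$, so they are such Puiseux series. For every nonzero Puiseux series $f$, the form $d\log f$ contains no negative power of $z$. Moreover, for $z=0$ and $u\neq w$ the point $\Gamma(u)\in\lie q$ lies over the product of the two big cells. This is an open condition, so every $w_j$ specializes to $w$ at $z=0$. By \eqref{sympl}, the form $\omega=(\pi'-\pi'')^{-1}$ contains no negative power of $z$, and its constant term is
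$$\omega_0=\beta\wedge dw$$
for some $1$-form $\beta$. In particular $\operatorname{rank}\omega_0\le2$.

Now $\omega\Pi=z\cdot\mathrm{id}$. If $\Pi_0\eta=0$ for a covector $\eta$ constant in $z$, then $\Pi\eta=zv$ with $v$ regular. Hence $\eta=\omega v$, and at $z=0$ this gives $\eta\in\operatorname{im}\omega_0$. So $\dim\ker\Pi_0\le2$.
\end{proof}

\begin{lem}\label{root}
There is $\alpha\in R^+$ such that $f_\alpha/u$ is transversal.
\end{lem}
\begin{proof}
Take $\phi$ as in Lemma~\ref{lower} and put $O=U[[u]]\phi$. By \eqref{upper}, $\dim TO\le\dim O+1$. So $O$ is stable under a subtorus $S\subseteq T$ of codimension at most one. The stabilizer of $\phi$ in $S\ltimes U[[u]]$ maps onto $S$, and hence contains a conjugate of $S$. Thus $O$ contains an $S$-fixed point, which is transversal and so nonzero.

At most one positive root $\alpha$ is trivial on $S$. The fixed point is therefore $\psi f_\alpha$, with $\psi$ a nonconstant polynomial in $u^{-1}$. The corresponding map $\bp^1\to Y$ factors through $\psi:\bp^1\to\bp^1$, so its intersection number with $D$ is divisible by $\deg\psi$. Hence $\deg\psi=1$, and we may rescale $u$.
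\end{proof}

\subsection{}
We can now prove Proposition~\ref{crit}. Let $\Gamma\in\cH$ be the curve $f_\alpha/u$, and let $S=(\ker\alpha)^\circ\subseteq T$. The fixed locus of a torus acting on a smooth $\ba^1$-scheme is again smooth over $\ba^1$. Hence $\Gamma$ deforms to a nonconstant map $\bp^1\to W^S$ through $(o,o)$. The connected component of $W^S$ through this point is $C_\alpha\times C_\alpha$. Therefore
$$\deg\Gamma^*\cL=n_1\lambda(h_\alpha)+n_2\mu(h_\alpha)\ge k_\alpha,$$
where $n_1,n_2\ge0$ are integers, not both zero.

The constant polynomial $1$ is a nowhere vanishing section of $\cL$ on $\lie q$. Its pull-back by $\Gamma$ therefore vanishes at $u=0$ to order $\deg\Gamma^*\cL$. For $s\in\cS$ the polynomial $p=s|_{\lie q}$ lies in $M_{\lambda,\mu}$, so $p(f_\alpha/u)$ has a pole of order at most $k_\alpha$. Thus $\Gamma^*s$ is a regular section of $\Gamma^*\cL$ for every $s\in\cS$. But $\cS$ generates $\cL(aD^\circ)$ and $\Gamma$ meets $D^\circ$. Hence $a\le0$. \qed

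\section{The classical cases and the case $G_2$}\label{section6}

In this section we prove Proposition~\ref{check}.

\subsection{}
We first construct elements of the spaces $\cA_\lambda$. Let $V$ be a $G$-module with a weight basis $v_1,\dots,v_M$ such that each $F_k=\langle v_1,\dots,v_k\rangle$ is $B$-stable. Let $\eta_k\in P^+$ be the weight of $\Lambda^kF_k$. For $a+b\le M$ let $\xi_{ab}$ be the coefficient of $v_{M+1-b}$ in $\xi v_a$; it is a linear form on $\lie q$. The map $\xi:F_k\to V/F_k$ has the entries $\xi_{ab}$ with $a\le k$ and $b\le M-k$. We call $a$ the row and $b$ the column.

\begin{lem}\label{minors}
\begin{enumerate}
\item Every minor of $(\xi_{ab})_{a\le k,\,b\le M-k}$ lies in $\cA_{\eta_k}$.
\item Suppose that $V$ has an invariant symmetric form with $(v_a,v_b)=\delta_{a+b,M+1}$, and that $2k\le M$. Then
$$Q_k=\sum_{k<b\le M-k}\xi_{kb}\,\xi_{k,M+1-b}\in\cA_{\eta_k}.$$
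\end{enumerate}
\end{lem}
\begin{proof}
A point $(x',x'')\in W$ gives two translates $F',F''$ of $F_k$.

(1) For linear forms $\phi_1,\dots,\phi_{k+s},\chi_1,\dots,\chi_{k-s}$ on $V$, consider the map
$$F'\oplus F''\to\bc^{2k},\qquad (v',v'')\mapsto\bigl(\phi_i(v'+v''),\chi_j(v')\bigr).$$
Its determinant is a section of $L_{\eta_k,\eta_k}$. On $\Delta$ the map has corank at least $s$, so this section lies in $I^s$. Given a minor of size $s$, let the $\phi_i$ be the coordinates of $v_1,\dots,v_k$ and of the $s$ chosen columns. Let the $\chi_j$ be the coordinates of the $k-s$ omitted rows. The term of degree $s$ at $(\exp(\xi)o,o)$ is then the given minor, up to sign.

(2) Contracting a generator of $\Lambda^kF'$ with $v_1^*\wedge\dots\wedge v_{k-1}^*$ gives an isotropic vector $v(x')\in F'$. The pairing $(v(x'),v(x''))$ is a section of $L_{\eta_k,\eta_k}$. In a local trivialization it equals $-\frac12(v(x')-v(x''),v(x')-v(x''))$, so it lies in $I^2$. The derivative of $v$ at $o$ in the direction $\xi\in\lie n^-$ is $\pm\xi v_k$, and $(\xi v_k,\xi v_k)=Q_k$ because $\xi_{kk}=0$.
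\end{proof}

\subsection{}
By a \emph{degree function} we mean the negative $\kappa$ of a real valuation on $\bc(\lie q)$ which is trivial on $\bc$. Thus $\kappa(pp')=\kappa(p)+\kappa(p')$ and $\kappa(p+p')\le\max\{\kappa(p),\kappa(p')\}$.

\begin{lem}\label{test}
Let $\sigma\in\cA_{2\rho}$ be a form whose initial monomial, for some term order, is the product of all $N$ coordinates. Let $H\subseteq GL(\lie q)$ be a connected algebraic group with $H\sigma\subseteq\cA_{2\rho}$. If \textup{(K)} fails, then there is an $H$-invariant degree function $\kappa$ which is positive on some linear form and satisfies $\kappa(p)\le\kappa(\sigma)$ for all $p\in\cA_{2\rho}$.
\end{lem}
\begin{proof}
If $\cA_{2\rho}$ has no nonzero form of degree greater than $N$, take the ordinary degree. Otherwise let $p_0$ be such a form. The divisor of $\sigma$ is lc on $\bp(\lie q)$, by degeneration to the initial monomial and semicontinuity of the threshold \cite{DK}.

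Let $m$ be a common multiple of all positive differences of degrees occurring in $\cA_{2\rho}$. Let $\lie a$ be the ideal sheaf generated by the forms of degree $mN$ in $\cA_{2m\rho}$. It contains $\sigma^m$, so $\lct\lie a\ge1/m$. If the inequality were strict, then for large $r$
$$1/\lct(\lie a^rp_0)\le r/\lct\lie a+1/\lct p_0<rm+1,$$
and (K) would hold with $rm+1$ in place of $m$. Hence there is a divisor $F$ over $\bp(\lie q)$, of log discrepancy $A>0$, with $\ord_F\lie a=mA$.

It follows that $\ord_Fp\ge A$ for all forms $p\in\cA_{2\rho}$ of degree $N$, with equality for $\sigma$. So $F$ is an lc place of the lc ideal generated by $H\sigma$. On an $H$-equivariant log resolution of this ideal, $F$ is a monomial valuation in $H$-stable divisors. Hence $\ord_F$ is $H$-invariant.

Let $p,p'\in\cA_{2\rho}$ be forms of degrees $d<N<d'$. Some product $p^jp'^{\,m-j}$ has degree $mN$ and so lies in $\lie a$. This gives
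$$\frac{A-\ord_Fp}{N-d}\le\frac{\ord_Fp'-A}{d'-N}.$$
Let $c$ be the maximum of the left side over all such $p$. Taking $p=1$ shows that $c>0$. Define $\kappa(p)=c\deg p-\ord_Fp$ on forms, and on other polynomials take the maximum over the homogeneous components. Then $\kappa\le cN-A=\kappa(\sigma)$ on $\cA_{2\rho}$, and $\kappa=c$ on a general linear form.
\end{proof}

From now on we suppose that (K) fails and derive a contradiction. Given $\kappa$ as in the lemma, put $m(\lambda)=\max\kappa(\cA_\lambda)\ge0$. Replacing one factor at a time shows:
\begin{equation}\label{tight}
\text{if }\sigma=\prod\sigma_j,\quad \sigma_j\in\cA_{\lambda_j},\quad\sum\lambda_j=2\rho,\quad\text{then}\quad\kappa(\sigma_j)=m(\lambda_j)\text{ for all }j.
\end{equation}

\subsection{}
Let $\lie g$ be classical of rank $n$, and let $V$ be the vector representation. In type $A_n$ the $\xi_{ab}$ are coordinates on $\lie q$. In type $C_n$, after changing signs of columns, the array is symmetric and the entries with $a\le b$ are coordinates. In types $B_n$ and $D_n$, with a basis as in Lemma~\ref{minors}(2), it is skew and the entries with $a<b$ are coordinates.

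Let $2\le j\le2n$, omitting $j=2n$ in type $D_n$, and put
$$\Delta_j=\det(\xi_{a,\,a'+M-j}),\qquad \max\{1,1+j-M\}\le a,a'\le\lfloor j/2\rfloor.$$
Every coordinate occurs on the diagonal of exactly one of these matrices. Use the lexicographic order in which the coordinates decrease row by row, from left to right. The largest variable in the matrix of $\Delta_j$ is its first diagonal entry, and it occurs only once. By induction on the size, the initial monomial of $\Delta_j$ is the product of the diagonal entries. Hence $\sigma=\prod_j\Delta_j$ has the initial monomial required in Lemma~\ref{test}. By Lemma~\ref{minors},
\begin{equation}\label{member}
\Delta_j\in\cA_{\eta_{\lfloor j/2\rfloor}}\cap\cA_{\eta_{\lceil j/2\rceil}}.
\end{equation}

\emph{Types $A_n$ and $C_n$.} Here $\eta_k=\varpi_k$ for $k\le n$. Fix $i$. Assign to $\Delta_{2k}$ the weight $\varpi_k$. Assign to $\Delta_{2k+1}$ the weight $\varpi_k$ if $k<i$, and $\varpi_{k+1}$ if $k\ge i$. These weights add up to $2\rho-\varpi_i$, so we can include a factor $1\in\cA_{\varpi_i}$. Thus $\sigma\in\cA_{2\rho}$, and Lemma~\ref{test} applies with $H$ trivial. By \eqref{tight}, $m(\varpi_i)=0$ for every $i$. Each coordinate $\xi_{ab}$ lies in $\cA_{\varpi_a}$, so $\kappa\le0$ on all linear forms. This is a contradiction.

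\subsection{}
\emph{Types $B_n$ and $D_n$.} We have $\eta_n=2\varpi_n$ in type $B_n$ and $\eta_{n-1}=\varpi_{n-1}+\varpi_n$ in type $D_n$, and $\eta_k=\varpi_k$ for smaller $k$. In both cases $\sum_j\eta_{\lfloor j/2\rfloor}=2\rho$, so $\sigma\in\cA_{2\rho}$.

Let $H$ be the group of all upper triangular changes of the basis $v_1,\dots,v_M$, acting on the skew arrays $(\xi_{ab})_{a+b\le M}$ as on bilinear forms. It preserves the span of the minors in Lemma~\ref{minors}(1), so $H\sigma\subseteq\cA_{2\rho}$. Take $\kappa$ from Lemma~\ref{test} and put $m_k=m(\eta_k)$. By \eqref{tight} and \eqref{member},
$$\kappa(\Delta_j)=m_{\lfloor j/2\rfloor}.$$

Some coordinate $\xi_{ab}\in\cA_{\eta_a}$ has positive $\kappa$. Let $k$ be minimal with $m_k>0$; then $k\le n$, and $k\le n-1$ in type $D_n$. All entries in the rows $a<k$ have $\kappa\le0$. Since $\kappa(\Delta_{2k})=m_k$, there is $b\le M-k$ with
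\begin{equation}\label{big}
\kappa(\xi_{kb})\ge m_k.
\end{equation}

Let $k\le l\le n-1$. The minor $\Delta_{2l+1}$ uses the rows $1,\dots,l$ and the columns $M-2l,\dots,M-l-1$. It maximizes $\kappa$ among the minors of size $l$ in these rows and in the columns up to $M-l$. By Cramer's rule, column $M-l$ is a combination of the columns of $\Delta_{2l+1}$ with coefficients satisfying $\kappa\le0$. Hence
$$\kappa(\xi_{k,M-l})\le\max_{b<M-l}\kappa(\xi_{kb}).$$
Applying this for $l=k,\dots,n-1$, we may assume that $b\le M-n$ in \eqref{big}. Also $b>k$, by skew symmetry and the minimality of $k$.

Put $b'=M+1-b$, so that $b\le b'\le M-k$. If $b<b'$, then an element of $H$ sends $\xi_{kb'}$ to $\xi_{kb'}+\xi_{kb}$. In all cases, therefore, $\kappa(\xi_{kb'})\ge\kappa(\xi_{kb})\ge m_k$. The monomials of $Q_k$ have distinct weights for the diagonal torus of $H$, and the space $\{p:\kappa(p)\le\kappa(Q_k)\}$ is stable under this torus. It follows that
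$$\kappa(Q_k)\ge\kappa(\xi_{kb}\xi_{kb'})\ge2m_k>m_k.$$
This contradicts $Q_k\in\cA_{\eta_k}$.

\subsection{}
\emph{Type $G_2$.} Let $V=V(\varpi_1)$, the $7$-dimensional orthogonal module. Then $\eta_1=\varpi_1$ and $\eta_2=\varpi_2$. Let $x_{ij}$ be the coordinate on $\lie q$ belonging to the root $i\alpha_1+j\alpha_2$. Up to nonzero constants, the coefficients in $\xi v_1$ and $\xi v_2$ are
$$\begin{array}{c|ccccc}
&v_2&v_3&v_4&v_5&v_6\\ \hline
\xi v_1&x_{10}&x_{11}&x_{21}&x_{31}&x_{32}\\
\xi v_2&&x_{01}&x_{11}&x_{21}&0
\end{array}$$
Let $\Delta',\Delta''\in\cA_{\varpi_2}$ be the minors formed with $v_3,v_4$ and with $v_4,v_5$. Use the lexicographic order with $x_{10}>x_{01}>x_{11}>x_{21}>x_{31}>x_{32}$. The initial monomials of $Q_1,\Delta',\Delta''$ are $x_{10}x_{32}$, $x_{01}x_{21}$ and $x_{11}x_{31}$. So Lemma~\ref{test} applies to $\sigma=1\cdot Q_1\Delta'\Delta''$ with $H$ trivial, where $1,Q_1\in\cA_{\varpi_1}$.

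By \eqref{tight}, $m(\varpi_1)=0$. Hence $\kappa\le0$ on all coordinates other than $x_{01}$. As $\Delta''$ does not involve $x_{01}$, we get $m(\varpi_2)=\kappa(\Delta'')\le0$. But $x_{01}\in\cA_{\varpi_2}$, so $\kappa\le0$ on all linear forms, a contradiction. This completes the proofs of Proposition~\ref{check} and Theorem~\ref{mainthm}. \qed

\section{The cases $E_7$ and $E_8$}\label{section7}

In this section we prove Theorem~\ref{counter}.

\subsection{}
Let $\lie g$ be of type $E_7$. Identify $\lie h$ with $\lie h^*$ so that roots have square length $2$. The Kostant cascade consists of the seven orthogonal roots
$$\theta=2234321,\quad\beta=0112221,\quad\gamma=0112100,\quad\alpha_2,\ \alpha_3,\ \alpha_5,\ \alpha_7,$$
where the first three are given by their coefficients in the simple roots. Let $\mathbf e$ and $\mathbf f$ be the sums of the corresponding $e_\alpha$ and $f_\alpha$. The orbit $B\cdot\mathbf f$ is dense in $\lie q$ \cite{Kos}. Put
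$$\lambda=\varpi_5=\tfrac12(3\theta+2\beta+\gamma+\alpha_5),\qquad\mu=\varpi_3=\tfrac12(3\theta+\beta+\gamma+\alpha_3),$$
$$\delta=\lambda-\mu=\tfrac12(\beta-\alpha_3+\alpha_5),\qquad\tau=\delta+\alpha_3=\tfrac12(\beta+\alpha_3+\alpha_5).$$
Both $\delta$ and $\tau$ are weights of the minuscule module $V(\varpi_7)$.

Let $V$ be a $G$-module. By Frobenius reciprocity, $\Hom_G(V^*,\cS_{\lambda,\mu})$ is the space of polynomial maps $\varphi:\lie q\to V$ which have components in $M_{\lambda,\mu}$ and satisfy
\begin{equation}\label{equiv}
\varphi(b\xi)=(\lambda+\mu)(b)^{-1}\,b\varphi(\xi),\qquad b\in B.
\end{equation}
We call these maps \emph{covariants}. A covariant is determined by its value at $\mathbf f$.

By \cite{PRV}, the assignment $\Phi\mapsto y=\Phi(v_\lambda\otimes v_{-\mu})$ identifies $\Hom_G(V(\lambda)\otimes V(\mu),V)$ with
\begin{equation}\label{prv}
\{y\in V_\delta:\ e_{\alpha_3}^2y=0\text{ and }e_{\alpha_i}y=0\text{ for }i\neq3\}.
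\end{equation}
A nonzero $\Phi$ is an invariant $V$-valued section of $L_{\lambda,\mu}$. By Lemma~\ref{dual}, its leading term along $\Delta$ is a nonzero covariant. The pairings of $\mu$ with the seven cascade roots add up to $6$. A computation in the seven commuting copies of $SL_2$ therefore gives
$$\Phi(v_\lambda\otimes\exp(z\mathbf f)v_\mu)=Cz^6\exp(z^{-1}\mathbf e)y,\qquad C\ne0.$$
So if $j$ is maximal with $\mathbf e^jy\neq0$, then this covariant has degree $6-j$, and its value at $\mathbf f$ is a nonzero multiple of $\mathbf e^jy$. The filtration by $j$ is an analogue of the one in \cite{Br}.

For example, $y=v_\delta\in V(\varpi_7)$ satisfies \eqref{prv}, with $\mathbf ev_\delta=v_\tau$ and $\mathbf e^2v_\delta=0$. We obtain a covariant
$$\varphi:\lie q\to V(\varpi_7),\qquad\deg\varphi=5,\qquad\varphi(\mathbf f)=v_\tau.$$

\subsection{}
We use the following standard facts \cite{MP}. There is a surjection
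$$\pr:V(\varpi_7)\otimes\lie g\to V(\varpi_2).$$
The weights of the $912$-dimensional module $V(\varpi_2)$ are $576$ extremal weights of square length $7/2$, and the $56$ weights of $V(\varpi_7)$, which have square length $3/2$ and multiplicity $6$. For a weight $\epsilon$ of $V(\varpi_7)$ and a root $\alpha$ it follows that
\begin{equation}\label{pr}
\pr(v_\epsilon\otimes e_\alpha)=0\ \text{ if }(\epsilon,\alpha)=1,\qquad\pr(v_\epsilon\otimes e_\alpha)\ne0\ \text{ if }(\epsilon,\alpha)=0.
\end{equation}
The first statement holds by comparing lengths. For the second, the tensors with $(\epsilon,\alpha)=0$ span the weight spaces of square length $7/2$, and the Weyl group permutes these pairs transitively.

For $h\in\delta^\perp$ put $y_h=\pr(v_\delta\otimes h)$. If $\alpha$ is a root orthogonal to $\delta$, then
$$e_\alpha y_h=-\alpha(h)\pr(v_\delta\otimes e_\alpha).$$
These roots span $\delta^\perp$. So $h\mapsto y_h$ is injective, and hence an isomorphism onto $V(\varpi_2)_\delta$. The conditions in \eqref{prv} for $i=3,5$ hold automatically, since $\delta+2\alpha_3$ and $\delta+\alpha_5$ have square length $11/2$. The others say that $\alpha_i(h)=0$ for $i=1,2,4,6,7$, which in $\delta^\perp$ means $h\in\bc\varpi_3$. Thus $V(\varpi_2)$ occurs exactly once in $V(\lambda)\otimes V(\mu)$.

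For $h=\varpi_3$ we have $[\mathbf e,h]=-(3e_\theta+e_\beta+e_\gamma+e_{\alpha_3})$. By \eqref{pr},
\begin{equation}\label{true}
\mathbf e^2y_h=-6\pr(v_\tau\otimes e_\theta)-2\pr(v_\tau\otimes e_\gamma),\qquad\mathbf e^3y_h=0.
\end{equation}
The two summands are nonzero and have different weights. We obtain a covariant with values in $V(\varpi_2)$ whose value at $\mathbf f$ is not a weight vector.

\subsection{}
We now construct a second one. Let $x_\theta$ be the coordinate on $\lie q$ belonging to $\theta$, and put
$$\vartheta=\frac{\pr(\varphi\otimes e_\theta)}{x_\theta}.$$
Since $e_\theta$ and $x_\theta$ are $B$-eigenvectors of the same weight, $\vartheta$ satisfies \eqref{equiv}. Write $\varphi=\sum\varphi_\epsilon v_\epsilon$. By \eqref{pr}, only the components with $(\epsilon,\theta)\le0$ contribute to $\vartheta$. Such a component lies in $S^5(\lie n^+)$ and has weight $\lambda+\mu-\epsilon$, whose pairing with $\theta$ is at least $6$. Every positive root other than $\theta$ has pairing at most $1$ with $\theta$. Hence every monomial of $\varphi_\epsilon$ contains $x_\theta$, and $\vartheta$ is a polynomial map.

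The space $M_{\lambda,\mu}$ is defined by bounds on the degree in certain directions. It therefore contains every factor of each of its nonzero elements. So $\vartheta$ is a covariant. Its value at $\mathbf f$ is a nonzero multiple of the weight vector $\pr(v_\tau\otimes e_\theta)$, so it is independent of the covariant given by \eqref{true}. By Lemma~\ref{dual}, $V(\varpi_2)$ occurs at least twice in $\cF_{\varpi_5,\varpi_3}$.

\subsection{}
Finally let $\lie g$ be of type $E_8$, and let $\lie p$ be the standard parabolic subalgebra with Levi factor of type $E_7$. Let $\cF'$ be the module $\cF_{\varpi_5,\varpi_3}$ for $E_7$, and let $r$ be its top degree. Take $\lambda=\varpi_5+m\varpi_8$ and $\mu=\varpi_3+m\varpi_8$ with $m\ge r$. Extend $\cF'$ to $\lie p[t]/t^2$ so that its generator $v$ has weight $\lambda+\mu$, and induce to $\lie g[t]/t^2$. Define the depth of a weight $\nu$ as the coefficient of $\alpha_8$ in $\lambda+\mu-\nu$. The part of depth zero of the induced module is $\cF'$.

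Divide by the submodule generated by $f_{\alpha_8}^{2m+1}v$ and by the vectors $(f_\alpha\otimes t)^{k_\alpha+1}v$ with $\alpha$ outside $E_7$. The latter vectors have degree greater than $r$. The first is killed by $\lie n^+$ and has depth $2m+1$, and each $e_\alpha\otimes t$ lowers the depth by at most two. By the PBW theorem, the submodule contains no nonzero vector of depth zero and degree at most $r$. So the quotient still contains $\cF'$. It is integrable, and hence a quotient of $\cF_{\lambda,\mu}$.

The part of depth zero of $V(\lambda)\otimes V(\mu)$ is the $E_7$-module $V(\varpi_5)\otimes V(\varpi_3)$, which has smaller dimension than $\cF'$. Thus \eqref{surj} is not injective. \qed

\end{document}
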